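\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\cc}{\mathfrak c}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}
\title[On injective Banach spaces]{On injective Banach spaces which are not isomorphic to Banach lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct, in ZFC, a complemented subspace of a space $\ell_\infty(\Gamma)$
which is not isomorphic to any Banach lattice. Thus an injective Banach space
need not be isomorphic to a $1$-injective one, nor to any space $C(L)$.
The construction also gives an infinite dimensional $1$-injective space which
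is not isomorphic to its square.
\end{abstract}
\maketitle

\section{Introduction}

For $1\le p<\infty$, $p\ne2$, whether a subspace of $L_p$ is complemented
depends on its position and not only on its isomorphic type \cite{R70a,B81}.
Position matters less for more exact copies. By results of Dor \cite{D75},
Schechtman \cite{S79} and Alspach \cite{A83}, almost isometric copies of
$1$-complemented subspaces are complemented. Randrianantoanina \cite{Ra99}
proved that isometries preserve complementation, with its constant, unless
$p=4,6,\dots$. At $p=\infty$ position does not matter at all: a subspace of
$\ell_\infty(\Gamma)$ is complemented exactly when it is \emph{injective},
that is, complemented in every Banach space containing it. What remains at
this endpoint is to identify the injective spaces.

A space is \emph{$\lambda$-injective} if these projections can always be chosen
of norm at most $\lambda$. Goodner, Nachbin and Kelley \cite{G50,N50,K52} showed
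that the $1$-injective spaces are the spaces $C(K)$ with $K$ \emph{Stonean},
i.e.\ compact and extremally disconnected. It is a classical question whether
every injective space is isomorphic to one of these, or at least to some
$C(L)$ (see \cite{R70b,Z03,ACCGM}). The answer is positive for complemented
subspaces of $\ell_\infty$ \cite{L67} and for biduals \cite{H78}. To our
knowledge the general question has remained open. The closest negative results
are those of Plebanek and Salguero-Alarc\'on \cite{PS23} and of de Hevia,
Mart\'inez-Cervantes, Salguero-Alarc\'on and Tradacete \cite{HMST}, which give a
complemented subspace of a space $C(K)$ that is not isomorphic to a Banach
lattice. There $K$ is scattered, so the subspace does not contain
$\ell_\infty$ and hence is not injective \cite{R70c}.

In this paper we answer the question in the negative. We prove that
\emph{there is an injective Banach space which is not isomorphic to any Banach
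lattice} (Theorem~\ref{main}). No additional set-theoretic axioms are used.

Our space has the form $(\bigoplus_h C(K_h,E_h))_\infty$, where the $K_h$ are
disjoint clopen subsets of a Stonean space $K$ and the $E_h$ are finite
dimensional. Ordinarily the decomposition method erases the geometry of the
$E_h$ from such a sum. In Section~\ref{transfer} we isolate a rigidity property
of $K$ which prevents this: if the sum is isomorphic to a lattice, then the
$E_h$ have uniformly unconditional bases. In Section~\ref{stonean} we construct
a rigid $K$. In Section~\ref{example} we construct uniformly injective spaces
$E_h$ without such bases. The existence of these is the subject of the finite
dimensional $P_\lambda$ problem \cite[Problem~23]{LS}. They cannot exist when
$\lambda$ is close to $1$ (Zippin \cite{Z81}; see also \cite{Ko}), and we make
no attempt to keep $\lambda$ small.

Several ideas come from earlier work. Reducing operators to multiplications is
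the theme of Koszmider's spaces with few operators \cite{K04}. Making a Boolean
algebra rigid by attaching different stationary sets to its different parts is
a method of Shelah \cite{Sh83}, and our graph is of the type studied by Hajnal
and M\'at\'e \cite{HM75}. In Section~\ref{example} we use the signed cube from
Huang's paper \cite{Hu19}, and a factorization estimate suggested by Wyner's
common information \cite{W75}.

Scalars are real, except in Remark~\ref{complex}. We follow \cite{LT2} for
Banach lattices and \cite{J03} for set theory. We use the standard facts that
$\ell_\infty$-sums of $1$-injective spaces are $1$-injective, and that a space
is $\lambda$-injective if its identity factors through a $1$-injective space
with product of norms at most $\lambda$.

\section{Lattice structure of sums of spaces $C(K_h,E_h)$ when $K$ is rigid}
\label{transfer}

If $K$ is Stonean, then $C(K)$ is order complete and its norm bounded sets are
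order bounded. Hence the Riesz--Kantorovich theorem (see
\cite[Chapter~1]{AB06}) takes the following form.

\begin{thm}\label{RK}
Let $Y$ be a Banach lattice and let $K$ be Stonean. The space of all bounded
operators from $Y$ to $C(K)$ is a Banach lattice under the operator norm, and
$|S|y=\sup\{|Sz|:|z|\le y\}$ for $y\ge0$.
\end{thm}

Let $K$ be Stonean and let $E$ be finite dimensional. For clopen $b\subset K$ we
denote by $P_b$ the multiplication by $\one_b$. For $g\in C(K,E^*)$ we define
$M_g:C(K,E)\to C(K)$ by $(M_gf)(k)=\langle g(k),f(k)\rangle$. Call an operator
$T:C(K,E)\to C(K)$ \emph{negligible} if, for every $\e>0$, every nonempty clopen
set contains a nonempty clopen set $b$ with $\|P_bTP_b\|\le\e$. This estimate
passes to clopen subsets of $b$, so the negligible operators form a linear
space.

\begin{lem}\label{diag}
For every operator $T:C(K,E)\to C(K)$ there is a unique $D(T)\in C(K,E^*)$ such
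that $T-M_{D(T)}$ is negligible. The map $D$ is linear, $\|D(T)\|\le\|T\|$, and
$D(P_bT)=\one_bD(T)$ for clopen $b$.
\end{lem}

\begin{proof}
Since $\|P_bM_gP_b\|=\sup_{k\in b}\|g(k)\|$, negligibility of $T-M_g$ implies
$\|g\|\le\|T\|$. This gives all the assertions except existence. To prove
existence we may pass to coordinates and assume that $E=\mathbb R$. By
Theorem~\ref{RK} we may also assume that $T\ge0$.

For a finite clopen partition $\pi$ of $K$ put
$g_\pi=\sum_{a\in\pi}\one_aT\one_a$, and let $g$ be the infimum of these
functions in the lattice $C(K)$. Then $g\one_a\le T\one_a$ for every clopen $a$,
so $T-M_g\ge0$. Let $b_0$ be clopen and nonempty, and let $\e>0$. Since
$g+\e\one_{b_0}$ is not a lower bound for the $g_\pi$, there are $\pi$,
$a\in\pi$ and a nonempty clopen set $b\subset a\cap b_0$ on which
$g_\pi-g<\e$. On $b$ we have
\[
0\le (T-M_g)\one_b\le (T-M_g)\one_a=g_\pi-g<\e .
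\]
By positivity, $\|P_b(T-M_g)P_b\|\le\e$.
\end{proof}

We will say that a Stonean space $K$ is \emph{rigid} if every nonempty clopen
set contains a clopen set $b$ which has a family $(x_v)_{v\in I}$ of nonempty
clopen subsets with the following property.

\begin{itemize}
\item[(R)] Suppose that each $v\in I$ is given a label from a countable set and
a nonempty open set $O_v\subset K\setminus b$. Then for every $r\ge1$ there is a
set $\sigma\subset I$ of $r$ indices with the same label such that the sets
$x_v$, $v\in\sigma$, are pairwise disjoint and
$\bigcap_{v\in\sigma}O_v\ne\emptyset$.
\end{itemize}

Now let $K$ be rigid, let $K_1,K_2,\dots$ be disjoint nonempty clopen subsets of
$K$, and let $E_1,E_2,\dots$ be nonzero finite dimensional spaces. Put
\begin{equation}\label{X}
X=\Big(\bigoplus_{h=1}^\infty C(K_h,E_h)\Big)_\infty .
\end{equation}
Suppose that $\Phi$ is an isomorphism of $X$ onto a Banach lattice $Y$, and put
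$C=\|\Phi\|\|\Phi^{-1}\|$. Fix $h$. Let $E=E_h$, let $J:C(K_h,E)\to X$ be the
inclusion, and let $\cM$ be the Banach lattice of operators from $Y$ to
$C(K_h)$. For clopen $b\subset K_h$, the operator $P_b$ acts on $X$ by
multiplying the $h$-th coordinate by $\one_b$ and annihilating the other
coordinates.

\begin{lem}\label{ideal}
Let $S,S'\in\cM$ and $|S'|\le|S|$. If $S\Phi J$ is negligible, then so is
$S'\Phi J$.
\end{lem}

\begin{proof}
Suppose that $g=D(S'\Phi J)\ne0$. Choose $e\in E$ such that
$\langle g,e\rangle\ge3$ on some nonempty clopen set. Passing to subsets, we
find a clopen set $b\subset K_h$ with a family $(x_v)$ satisfying (R), such that
$\langle g,e\rangle\ge3$ on $b$ and
\begin{equation}\label{small}
\|P_b(S'\Phi J-M_g)P_b\|\le\frac1{\|e\|},\qquad
\|P_bS\Phi JP_b\|\le\frac1{2C\|e\|}.
\end{equation}
Put $u_v=\Phi J(\one_{x_v}e)$. By \eqref{small},
$|S||u_v|\ge|S'u_v|\ge2$ on $x_v$. By Theorem~\ref{RK} there is $y_v\in Y$ with
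$|y_v|\le|u_v|$ such that $|Sy_v|>1$ at some point of $x_v$.

Let $f_v=\Phi^{-1}y_v$. Then $\|f_v\|\le C\|e\|$, so \eqref{small} gives
$|S\Phi P_bf_v|\le1/2$ on $b$. Therefore
\[
\|f_v-P_bf_v\|\ge c:=(2\|S\|\|\Phi\|)^{-1}\qquad\text{for every }v.
\]
Fix a countable dense subset of the unit sphere of each $E_l^*$. For each $v$
there are an index $l$, a functional $\varphi$ in the corresponding countable
set, and a nonempty open set $O_v\subset K_l\setminus b$ on which
$\langle\varphi,f_v\rangle>c/2$. We apply (R), with $(l,\varphi)$ as the label
of $v$. For every $r$ we obtain a set $\sigma$ of $r$ indices such that the
$x_v$, $v\in\sigma$, are disjoint and
\begin{equation}\label{lower}
\Big\|\sum_{v\in\sigma}f_v\Big\|\ge cr/2 .
\end{equation}

On the other hand, the Cauchy--Schwarz and Khintchine inequalities give
\[
\sum_{v\in\sigma}|u_v|\le\sqrt{3r}\,\operatorname*{Ave}_{\pm}
\Big|\sum_{v\in\sigma}\pm u_v\Big|
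\]
for real numbers, and hence in every Banach lattice \cite[1.d]{LT2}. Since the
$x_v$ are disjoint, $\|\sum_{v\in\sigma}\pm u_v\|\le\|\Phi\|\|e\|$ for all
signs. Consequently
\[
\Big\|\sum_{v\in\sigma}f_v\Big\|\le\|\Phi^{-1}\|\,
\Big\|\sum_{v\in\sigma}|u_v|\Big\|\le C\|e\|\sqrt{3r},
\]
which contradicts \eqref{lower} for large $r$.
\end{proof}

\begin{thm}\label{fibres}
Let $K$ be rigid and let $X$ be given by \eqref{X}. If $X$ is $C$-isomorphic to
a Banach lattice, then every $E_h^*$ has a $C$-unconditional basis.
\end{thm}

\begin{proof}
We keep the notation above. Fix $k\in K_h$ and define $Q:\cM\to E^*$ by
$Q(S)=D(S\Phi J)(k)$. Then $\|Q\|\le\|\Phi\|$. For $g\in C(K_h,E^*)$ define
$S_g\in\cM$ by applying $M_g$ to the $h$-th coordinate of $\Phi^{-1}y$. Then
$S_g\Phi J=M_g$ and $\|S_g\|\le\|\Phi^{-1}\|\|g\|$. Taking constant functions
$g$, we see that $Q$ has a right inverse of norm at most $\|\Phi^{-1}\|$. Hence
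$E^*$ is $C$-isomorphic to $\cM/\ker Q$.

We claim that $\ker Q$ is an ideal. Let $Q(S)=0$ and $|S'|\le|S|$. Put
$g=D(S\Phi J)$, so that $g(k)=0$ and $(S-S_g)\Phi J$ is negligible. By the Riesz
decomposition property,
\[
S'=S_1+S_2,\qquad |S_1|\le|S-S_g|,\qquad |S_2|\le|S_g|.
\]
Lemma~\ref{ideal} gives $Q(S_1)=0$. For every clopen neighborhood
$b\subset K_h$ of $k$ we have $|P_bS_2|\le|P_bS_g|$, and so
\[
\|Q(S_2)\|=\|Q(P_bS_2)\|\le\|\Phi\|\|P_bS_g\|\le C\sup_{k'\in b}\|g(k')\| .
\]
As $g$ is continuous and $g(k)=0$, it follows that $Q(S_2)=0$. This proves the
claim.

Thus $\cM/\ker Q$ is a finite dimensional Banach lattice, and so it has a
$1$-unconditional basis.
\end{proof}

Rigidity has a consequence already for scalar functions.

\begin{cor}\label{square}
If $K$ is rigid and nonempty, then $C(K)\oplus C(K)$ is not isomorphic to a
subspace of $C(K)$.
\end{cor}

\begin{proof}
Suppose that $T_1,T_2$ are operators on $C(K)$ with
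$\|T_1f_1+T_2f_2\|\ge\max_j\|f_j\|$ for all $f_1,f_2$. By Lemma~\ref{diag} there
are scalars $a_1,a_2$ and a clopen set $b$, with a family $(x_v)$ satisfying
(R), such that $\|P_bT_jP_b-a_jP_b\|\le1/4$ for $j=1,2$. Choose $c_1,c_2$ with
$\max_j|c_j|=1$ and $c_1a_1+c_2a_2=0$, and put $T=c_1T_1+c_2T_2$. The function
$T\one_{x_v}$ has norm at least $1$, and its modulus is at most $1/2$ on $b$. So
for a suitable sign, $\pm T\one_{x_v}>1/2$ on a nonempty open set
$O_v\subset K\setminus b$. Applying (R) with this sign as the label, we get
$\|T\|\ge r/2$ for every $r$, which is impossible.
\end{proof}

\section{Example of a rigid Stonean space}\label{stonean}

The space $K$ will be the Stone space of the algebra of regular open subsets of
a compact space $Z$, whose points are independent sets in a graph. Each basic
open subset of $Z$ will have its own part of the graph, built along its own
stationary set.

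Let $\kappa=\cc^+$, where $\cc=2^{\aleph_0}$. Split the set of ordinals below
$\kappa$ of cofinality $\omega$ into disjoint stationary sets $S_i$,
$i<\kappa$. For $\alpha\in\bigcup_iS_i$ we define recursively a set $V_\alpha$
of \emph{vertices of level $\alpha$}. We write
$V_{<\beta}=\bigcup_{\alpha<\beta}V_\alpha$. If $\alpha\in S_i$, then $V_\alpha$
consists of all pairs $v=(\alpha,N)$ such that
\[
N\subset\bigcup_{\beta\in S_i\cap\alpha}V_\beta
\quad\text{and}\quad
N\cap V_{<\beta}\text{ is finite for every }\beta<\alpha .
\]
We put $N(v)=N$. This set is countable, so $1\le|V_\alpha|\le\cc$ by induction.
Let $V^i=\bigcup_{\alpha\in S_i}V_\alpha$ and $V=\bigcup_iV^i$. Two vertices
$u,v$ are \emph{adjacent} if $u\in N(v)$ or $v\in N(u)$. Adjacent vertices lie in
the same $V^i$. A set is \emph{independent} if no two of its elements are
adjacent, and is a \emph{clique} if every two of them are.

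There are $\kappa$ pairs $(F,A)$ with $A\subset F\subset V$ and $F$ finite. For
each of them, $F\subset V_{<\min S_i}$ holds for all but at most $\cc$ indices
$i$. By recursion we can therefore list all these pairs, with repetitions of
$(\emptyset,\emptyset)$ allowed, as $(F_i,A_i)$, $i<\kappa$, in such a way that
$F_i\subset V_{<\min S_i}$.

Let $Z$ be the family of all independent sets $z\subset V$ such that, for
every $i$,
\begin{equation}\label{Z}
z\cap V^i\ne\emptyset\quad\Longrightarrow\quad z\cap F_i=A_i .
\end{equation}
This is a closed subset of $\{0,1\}^V$. Put $b_i=\{z\in Z:z\cap F_i=A_i\}$. By
\eqref{Z},
\begin{equation}\label{outside}
\text{a point of }Z\setminus b_i\text{ contains no vertex whose level is in }S_i .
\end{equation}

Call a finite set $F\subset V$ \emph{saturated} if $F_i\subset F$ whenever $F$
meets $V^i$. The vertices of $F_i$ have smaller levels than those of $V^i$. So,
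by K\"onig's lemma, every finite subset of $V_{<\gamma}$ lies in a saturated
subset of $V_{<\gamma}$. Also, if $F$ is saturated, then so is
$F\cap V_{<\gamma}$, and $z\cap F\in Z$ for every $z\in Z$.

A \emph{condition} is a pair $p=(F,A)$, where $F$ is saturated, $A\subset F$ and
$A\in Z$. We call $F$ the \emph{domain} of $p$. The sets
$[p]=\{z\in Z:z\cap F=A\}$ are clopen and form a base of $Z$, and $A\in[p]$. For
conditions $p=(F,A)$ and $s=(G,B)$ we have
\begin{equation}\label{compat}
A\cap G=B\cap F\text{ and }A\cup B\text{ independent}
\quad\Longrightarrow\quad A\cup B\in[p]\cap[s].
\end{equation}
Indeed, $A\cup B$ agrees with $A$ on $F$ and with $B$ on $G$, so it satisfies
\eqref{Z} by saturation.

\begin{lem}\label{ccc}
The space $Z$ satisfies the countable chain condition.
\end{lem}

\begin{proof}
Let $p_\xi=(G_\xi,B_\xi)$, $\xi<\omega_1$, be conditions. Passing to an
uncountable subfamily, we may assume that the $G_\xi$ form a $\Delta$-system
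with root $R$, that $B_\xi\cap R$ does not depend on $\xi$, and that
$B_\xi\setminus R=\{v_{\xi,1},\dots,v_{\xi,n}\}$, where for each $j$ the level
of $v_{\xi,j}$ is either constant or strictly increasing in $\xi$.

Choose $\eta\ge\omega^2$ such that $B_\eta\setminus R$ misses the countable set
$\bigcup_{\xi<\omega^2}\bigcup_{v\in B_\xi}N(v)$. For $u\in B_\eta$ and $j\le n$,
the set $\{\xi<\omega^2:v_{\xi,j}\in N(u)\}$ has order type at most $\omega$,
because $N(u)$ has only finitely many vertices up to any level below that of
$u$. Finitely many such sets cannot cover $\omega^2$. If $\xi<\omega^2$ lies in
none of them, then $B_\xi\cup B_\eta$ is independent, and
$[p_\xi]\cap[p_\eta]\ne\emptyset$ by \eqref{compat}.
\end{proof}

The next lemma is the main step. Its proof finds a single vertex which can be
added to cliques of every size.

\begin{lem}\label{clique}
Let $i<\kappa$. Suppose that each $v\in V^i$ is given a label in $\mathbb N$ and
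a nonempty open set $O_v\subset Z\setminus b_i$. Then for every $r\ge1$ there is
a clique $\sigma\subset V^i$ of $r$ vertices with the same label such that
$\bigcap_{v\in\sigma}O_v\ne\emptyset$.
\end{lem}

\begin{proof}
Let $\gamma\in S_i$. An \emph{$(m,r)$-configuration at $\gamma$} consists of a
clique $\sigma\subset V^i\setminus V_{<\gamma}$ of $r$ vertices with label $m$
and a condition $p=(F,A)$, such that $[p]\subset\bigcap_{v\in\sigma}O_v$ and
\begin{equation}\label{closed}
N(u)\cap V_{<\gamma}\subset F\qquad\text{for all }u\in A\setminus V_{<\gamma}.
\end{equation}
Its \emph{trace} is the condition $q=(F\cap V_{<\gamma},A\cap V_{<\gamma})$.
Note that $[p]\subset[q]$.

Every such clique $\sigma$ with $\bigcap_{v\in\sigma}O_v\ne\emptyset$ is part of
a configuration. To see this, start from any condition $p=(F,A)$ with $[p]$
inside the intersection. By \eqref{outside}, $A$ has no vertex of level
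$\gamma$, so the sets on the left of \eqref{closed} are finite. Add them to $F$
and saturate, leaving $A$ unchanged.

Call a triple $(m,r,q)$ \emph{frequent} if $q$ is the trace of an
$(m,r)$-configuration at $\gamma$ for unboundedly many $\gamma\in S_i$. For
$\beta<\kappa$ there are at most $\cc$ triples for which $q$ has domain in
$V_{<\beta}$. So there is $\theta(\beta)<\kappa$ such that none of these triples
which is not frequent occurs at any $\gamma\ge\theta(\beta)$. By stationarity,
choose $\gamma_0\in S_i$ such that $\theta(\beta)<\gamma_0$ for all
$\beta<\gamma_0$. Then
\begin{equation}\label{frequent}
\text{every configuration at }\gamma_0\text{ gives a frequent triple.}
\end{equation}

By Lemma~\ref{ccc}, every family of open subsets of $Z$ has a countable
subfamily whose union is dense in the union of the family. Hence there is a
countable set $\cT$ of frequent triples with the following property: if an open
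set meets $[q]$ for a frequent triple $(m,r,q)$, then it meets $[q']$ for some
$(m,r,q')\in\cT$. By \eqref{frequent}, $\cT$ is nonempty.

Using stationarity again, choose $\alpha\in S_i$, $\alpha>\gamma_0$, such that
for all $\beta<\alpha$ each triple in $\cT$ comes from a configuration at some
$\gamma\in(\beta,\alpha)$ whose clique and domain lie in $V_{<\alpha}$. List
$\cT$ in a sequence in which each triple appears infinitely often. Since
$\alpha$ has cofinality $\omega$, we can choose for the $n$-th term, $n\ge1$,
such a configuration $(\sigma_n,p_n)$ at $\gamma_n$, where
$\gamma_0<\gamma_n\uparrow\alpha$. Then
\[
v=\Big(\alpha,\ \bigcup_{n\ge1}\sigma_n\Big)
\]
is a vertex in $V^i$. Let $m$ be its label. We will prove by induction on $r$
that there is an $(m,r)$-configuration at $\gamma_0$ whose clique contains $v$.
For $r=1$ take the clique $\{v\}$.

Suppose that we have such a configuration for $r$, with trace $q$. Then $O_v$
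meets $[q]$, and $(m,r,q)$ is frequent. So $O_v$ meets $[q']$ for some
$(m,r,q')\in\cT$. Write $q'=(F',A')$, and choose a condition $s=(G,B)$ with
$[s]\subset O_v\cap[q']$. In particular $B\cap F'=A'$. Put
\[
H=G\cup\bigcup_{u\in B}N(u).
\]
By \eqref{outside}, no vertex of $B$ has level $\alpha$. If $u\in B$ has level
above $\alpha$, then $N(u)\cap V_{<\alpha}$ is finite. If $u$ has level below
$\alpha$, then all of $N(u)$ lies below the level of $u$. Therefore we can
choose $n$ such that the $n$-th triple is $(m,r,q')$ and
\begin{equation}\label{H}
H\cap V_{<\alpha}\subset V_{<\gamma_n}.
\end{equation}

We check that $p_n=(F,A)$ and $s$ satisfy the assumptions of \eqref{compat}. By
\eqref{H}, $F\cap G\subset F\cap V_{<\gamma_n}=F'$, and on $F'$ both $A$ and $B$
coincide with $A'$. Thus $A\cap G=B\cap F$. Since $A'\subset B$, no vertex of
$A'$ is adjacent to a vertex of $B$. Now let $u\in A\setminus A'$ and $u'\in B$.
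The level of $u$ is in $[\gamma_n,\alpha)$, so $u\notin N(u')$ by \eqref{H}. If
$u'\in N(u)$, then $u'\in V_{<\gamma_n}$ by \eqref{H}, and $u'\in F'$ by
\eqref{closed}. Then $u'\in A'\subset A$, which contradicts the independence of
$A$. So $A\cup B$ is independent.

It follows that $[s]\cap[p_n]\ne\emptyset$. Hence $\sigma_n\cup\{v\}$ is a clique
of $r+1$ vertices with label $m$, of levels above $\gamma_0$, whose open sets
have a common point. It is part of an $(m,r+1)$-configuration at $\gamma_0$, and
the induction is complete.
\end{proof}

\begin{prop}\label{rigid}
There is an infinite rigid Stonean space $K$ such that $C(K)$ has cardinality at
most $\cc^+$.
\end{prop}

\begin{proof}
Let $K$ be the Stone space of the complete Boolean algebra of regular open
subsets of $Z$. For clopen $O\subset Z$ let $\widehat O$ be the corresponding
clopen subset of $K$. The map $O\mapsto\widehat O$ is an embedding of Boolean
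algebras, and every nonempty open subset of $K$ contains $\widehat{[p]}$ for some
condition $p$.

Every condition $p$ equals $(F_i,A_i)$ for some $i$, and then $[p]=b_i$. For
$v\in V^i$ the set $Z_v=\{z\in Z:v\in z\}$ is a clopen subset of $b_i$. It is
nonempty: since $F_i$ is saturated and misses $V^i$, we have
$A_i\cup\{v\}\in Z$. If $u$ and $v$ are adjacent, then $Z_u\cap Z_v=\emptyset$.
Now take $b=\widehat{b_i}$ and $x_v=\widehat{Z_v}$, $v\in V^i$. To verify (R), we
shrink the given open sets to sets of the form $\widehat O$, with $O$ clopen,
nonempty and disjoint from $b_i$, and apply Lemma~\ref{clique}. Thus $K$ is
rigid.

If $(F_i,A_i)=(\emptyset,\emptyset)$, then $\{v\}\in Z$ for all $v\in V^i$, so
$Z$ and $K$ are infinite. By Lemma~\ref{ccc}, $Z$ has at most
$\kappa^{\aleph_0}=\kappa$ regular open sets. Hence $|C(K)|\le\kappa$.
\end{proof}

In particular, by Corollary~\ref{square}, the $1$-injective space $C(K)$ is not
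isomorphic to its square.

\section{Example of an injective space which is not a lattice}\label{example}

It remains to choose the spaces $E_h$. We will construct their duals as
uniformly complemented subspaces of finite dimensional $\ell_1$-spaces. Each of
them will carry a matrix which cannot be factored, with a fixed constant,
through an $\ell_1$-space of the same dimension as the subspace.

Matrices in this section act on spaces $\ell_1(\Omega)$ with $\Omega$ finite. The
norm of a matrix is thus the largest $\ell_1$-norm of a column. For a square
matrix $T$ put
\[
\rho(T)=\sup\sum_{z,x}|T(z,x)|^{1/6}\big(f(z)g(x)\big)^{5/6},
\]
where the supremum is over nonnegative $f,g$ with $\|f\|_1,\|g\|_1\le1$. For
nonnegative numbers the Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
\sum_j(s_jt_j)^{5/6}\le\Big(\sum_j\sqrt{s_jt_j}\Big)^{5/3}
\le\Big(\sum_js_j\Big)^{5/6}\Big(\sum_jt_j\Big)^{5/6}.
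\end{equation}
Hence $\rho(\Id)=1$ and $\rho(\bigoplus_jT_j)\le\max_j\rho(T_j)$. Permuting the
rows does not change $\rho$. Summing first over the variables of one factor
shows that $\rho(T\otimes T')\le\rho(T)\rho(T')$.

\begin{lem}\label{factor}
Let $T$ be an $n\times n$ matrix all of whose columns have norm $1$. Let $S$ be
an $n\times n$ matrix such that
\[
\sum_{z:\,T(z,x)\ne0}|S(z,x)-2T(z,x)|\le1\qquad\text{for every }x.
\]
If $S=AB$, where $B:\ell_1^n\to\ell_1^M$ and $A:\ell_1^M\to\ell_1^n$, then
\[
n\le2\rho(T)^6(\|A\|\|B\|)^5M .
\]
\end{lem}

\begin{proof}
Let $\alpha_l$ and $\beta_l$ be the $\ell_1$-norms of the $l$-th column of $A$
and of the $l$-th row of $B$. Then $\alpha_l\le\|A\|$ and
$\sum_l\beta_l\le n\|B\|$. Using $\min(s,t)\le s^{1/6}t^{5/6}$ and H\"older's
inequality, we get
\begin{align*}
n&\le\sum_{z,x}\min\big(2|T(z,x)|,|S(z,x)|\big)
\le\sum_{l=1}^M\sum_{z,x}\min\big(2|T(z,x)|,|A(z,l)B(l,x)|\big)\\
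&\le2^{1/6}\rho(T)\sum_{l=1}^M(\alpha_l\beta_l)^{5/6}
\le2^{1/6}\rho(T)M^{1/6}\big(n\|A\|\|B\|\big)^{5/6}.\qedhere
\end{align*}
\end{proof}

Next we need matrices with a small square for which $\rho$ is close to $1$. For
$x\in\{0,1\}^q$ let $x^{(j)}$ be obtained by changing the $j$-th coordinate.
Define operators on $\ell_1(\{0,1\}^q)$ by
\[
\gamma_je_x=(-1)^{x_1+\dots+x_{j-1}}e_{x^{(j)}},\qquad
W=\frac1q\sum_{j=1}^q\gamma_j .
\]
The $\gamma_j$ are anticommuting involutions, so $W^2=\Id/q$. All columns of $W$
have norm $1$.

\begin{lem}\label{cube}
$\rho(W)\le1+8q^{-1/72}$.
\end{lem}

\begin{proof}
Write $z\sim x$ for adjacency in the cube. Each vertex has $q$ neighbors, and two
distinct vertices have at most two common neighbors. Given $f,g$ as in the
definition of $\rho$, we must estimate
$q^{-1/6}\sum_{z\sim x}(f(z)g(x))^{5/6}$. Let $H=\{f>q^{-1/3}\}$ and
$H'=\{g>q^{-1/3}\}$. These sets have at most $q^{1/3}$ elements, so by H\"older's
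inequality $\sum_Hf^{5/6}$ and $\sum_{H'}g^{5/6}$ are at most $q^{1/18}$. Thus
the pairs with $z\in H$, $x\in H'$ contribute at most $q^{1/9}$ to the sum.

Consider the pairs with $z\in H$, $x\notin H'$. Each $z\in H$ has at most
$2q^{1/3}$ neighbors which are adjacent to another point of $H$. Such neighbors
contribute in total at most $q^{1/18}(2q^{1/3})^{1/6}\le2q^{1/9}$. The remaining
neighbors of different points of $H$ form disjoint sets. By H\"older's
inequality and \eqref{CS} they contribute at most
\[
q^{1/6}\Big(\sum_Hf\Big)^{5/6}\Big(\sum_{(H')^c}g\Big)^{5/6}.
\]
The pairs with $z\notin H$, $x\in H'$ are treated symmetrically. By \eqref{CS},
these two classes of pairs together contribute at most $q^{1/6}+4q^{1/9}$.

Finally, put $G(z)=\sum_{x\sim z,\,x\notin H'}g(x)$. Expanding the fourth power
and counting common neighbors, we obtain
\[
\sum_zG(z)^4\le q\sum_{x\notin H'}g(x)^4+2\le3 .
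\]
So the pairs with $z\notin H$, $x\notin H'$ contribute at most
\[
q^{1/6}\sum_{z\notin H}f(z)^{5/6}G(z)^{5/6}
\le q^{1/6-1/72}\sum_zf(z)^{19/24}\big(G(z)^4\big)^{5/24}\le3q^{1/6-1/72}.
\]
Altogether $\rho(W)\le1+5q^{-1/18}+3q^{-1/72}$.
\end{proof}

\begin{lem}\label{pack}
Let $m\ge2$, $R\ge1$ and $\delta>0$. There are a finite set $\Omega$ and
contractions $U_j,V_j$, $1\le j\le m$, on $\ell_1(\Omega)$ such that
\begin{itemize}
\item[(a)] $\|U_jV_{j'}\|\le\delta$ for $j\ne j'$;
\item[(b)] for $1\le r\le R$, all columns of $(U_jV_j)^r$ have norm $1$, and
$\rho\big((U_jV_j)^r\big)\le1+\delta$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\Omega_0$ be a product of copies of $\{0,1\}^q$, one for each ordered pair
$(j,j')$ of distinct elements of $\{1,\dots,m\}$. On $\ell_1(\Omega_0)$, let
$U_j^0$ act by $W$ in the factors $(j,\cdot)$ and let $V_j^0$ act by $W$ in the
factors $(\cdot,j)$. In the other factors they act by the identity. For
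$j\ne j'$ the product $U_j^0V_{j'}^0$ has $W^2$ in the factor $(j,j')$, so its
norm is at most $1/q$. The product $U_j^0V_j^0$ has $W$ or $\Id$ in every factor.

Put $\Omega=\Omega_0^R$. Let $V_j$ be $V_j^0$ acting on the first of these $R$
factors. Let $U_j$ be $U_j^0$ acting on the first factor, followed by a cyclic
permutation of the $R$ factors. For $r\le R$, the power $(U_jV_j)^r$ applies
$U_j^0V_j^0$ to $r$ different factors and then permutes the factors. Up to a
permutation of rows, it is a tensor product of identities and of at most $2mR$
copies of $W$. By Lemma~\ref{cube}, both assertions hold when $q$ is large.
\end{proof}

\begin{prop}\label{Gh}
Let $\lambda=4\cdot10^6$. For every $h\ge1$ there is a nonzero
$\lambda$-complemented subspace $G_h$ of some $\ell_1^{N_h}$ with the following
property. If the identity of $G_h$ factors through $\ell_1^M$ with product of
norms at most $C$, then
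\[
M\ge2^{h-7}(\lambda C)^{-5}\dim G_h .
\]
\end{prop}

\begin{proof}
Put $t=12000$, $m=2t$ and $w=30m=t^2/200$. Apply Lemma~\ref{pack} with $R=t^h$
and with $\delta$ so small that $3m\delta\le1/50$ and $(1+\delta)^h\le2$. Let
$U_j^{(l)},V_j^{(l)}$ denote $U_j,V_j$ acting on the $l$-th factor of
$\ell_1(\Omega^h)$. For words $v\in\{1,\dots,m\}^l$, $0\le l\le h$, define
contractions $A_v$ on $\ell_1(\Omega^h)$ by
\[
A_\emptyset=\Id,\qquad A_{vj}=A_v^{\,t}\,U_j^{(l+1)}V_j^{(l+1)} .
\]
Thus $A_v$ acts only on the first $l$ factors, and on the $s$-th of them it acts
by $(U_{v_s}V_{v_s})^{t^{l-s}}$. For $0\le l\le h$ let
\[
F_l=\ell_1\big((\mathbb Z/2t^{h-l}\mathbb Z)\times\{1,\dots,m\}^l\times\Omega^h\big),
\qquad\text{so that }\dim F_l=2^l\dim F_0 .
\]
We write $[a,v,u]=e_a\otimes e_v\otimes u$ for $u\in\ell_1(\Omega^h)$, and define
a contraction $T_l$ on $F_l$ by $T_l[a,v,u]=[a+1,v,A_vu]$. By Lemma~\ref{pack}(b),
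all columns of $T_h$ have norm $1$ and $\rho(T_h)\le2$.

Consider the polynomial
\[
\varphi(\zeta)=\Big(\frac2t\big(1+\zeta+\dots+\zeta^{t/2-1}\big)\Big)^2 .
\]
It has degree less than $t$, and its coefficients are nonnegative with sum $1$.
Moreover $(1-\zeta)^2\varphi(\zeta)=4t^{-2}(1-\zeta^{t/2})^2$. For $0\le l<h$
define $I_l:F_{l+1}\to F_l$ and $O_l:F_l\to F_{l+1}$ by
\begin{align*}
I_l[a,vj,u]&=\varphi(T_l)\,[ta,v,V_j^{(l+1)}u],\\
O_l[ta+s,v,u]&=\sum_{j=1}^m\,[a+1,vj,U_j^{(l+1)}A_v^{t-s}u]\qquad(0\le s<t).
\end{align*}
Since $A_v$ commutes with the operators on the $(l+1)$-st factor,
\[
O_lI_l[a,vj,u]=\sum_{j'=1}^m\,[a+1,vj',A_v^tU_{j'}^{(l+1)}V_j^{(l+1)}u].
\]
The term $j'=j$ is $T_{l+1}[a,vj,u]$, and the others are controlled by
Lemma~\ref{pack}(a). Thus
\begin{equation}\label{estimates}
\begin{gathered}
\|I_l\|\le1,\qquad\|O_l\|\le m,\qquad\|O_lI_l-T_{l+1}\|\le m\delta,\\
\|(1-T_l)^2I_l\|\le16/t^2 .
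\end{gathered}
\end{equation}

Let $F=(F_0\oplus\dots\oplus F_h)_1$ and $F^+=(F_1\oplus\dots\oplus F_h)_1$. The
space $F$ is our $\ell_1^{N_h}$. Define $\Delta:F^+\to F$ and $\Psi:F\to F^+$ by
\begin{align*}
(\Delta y)_l&=y_l-wI_ly_{l+1}&&(0\le l\le h),\\
(\Psi x)_l&=(1-T_l)^2x_l-w^{-1}(2-T_l)O_{l-1}x_{l-1}&&(1\le l\le h),
\end{align*}
where terms containing $y_0$ or $y_{h+1}$ are omitted. Since
$(1-T_l)^2+(2-T_l)T_l=1$, we have
\begin{align*}
(\Psi\Delta y-y)_l={}&(2-T_l)(O_{l-1}I_{l-1}-T_l)y_l-w(1-T_l)^2I_ly_{l+1}\\
&-w^{-1}(2-T_l)O_{l-1}y_{l-1}.
\end{align*}
By \eqref{estimates},
\[
\|\Psi\Delta-\Id\|\le3m\delta+\frac{16w}{t^2}+\frac{3m}w
\le\frac1{50}+\frac2{25}+\frac1{10}=\frac15 .
\]
Hence $\Lambda=(\Psi\Delta)^{-1}\Psi$ is a left inverse of $\Delta$, and
$\|(\Psi\Delta)^{-1}-\Id\|\le1/4$. The operator $P=\Id-\Delta\Lambda$ is a
projection on $F$ with kernel $\Delta F^+$, and
\[
\|P\|\le1+(1+w)\cdot\tfrac54\cdot\big(4+\tfrac1{10}\big)\le\lambda .
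\]
Let $G_h$ be its range. Then $\dim G_h=\dim F-\dim F^+=\dim F_0$.

Define $S:F_h\to F_h$ by $Sx=(Px)_h=x-(\Lambda x)_h$. For $x\in F_h$ we have
$\Psi x=(1-T_h)^2x\in F_h$, so $\|\Lambda x-\Psi x\|\le\|x\|$. Therefore
\[
\|S-(2T_h-T_h^2)\|\le1 .
\]
The operator $T_h$ changes the coordinate $a\in\mathbb Z/2\mathbb Z$ and $T_h^2$
preserves it, so their matrices have disjoint supports. Thus $S$ and $T_h$
satisfy the assumptions of Lemma~\ref{factor}. Since $S$ factors through $G_h$, a
factorization of the identity of $G_h$ as in the statement gives $S=AB$ with
$\|A\|\|B\|\le\lambda C$. Hence
\[
2^h\dim G_h=\dim F_h\le2^7(\lambda C)^5M .\qedhere
\]
\end{proof}

We can now combine the two constructions.

\begin{thm}\label{main}
There is an injective Banach space $X$, of cardinality at most $\cc^+$, which is
not isomorphic to any Banach lattice. In particular, $X$ is not isomorphic to
$C(L)$ for any compact Hausdorff space $L$.
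\end{thm}

\begin{proof}
Let $K$ be given by Proposition~\ref{rigid}. Since $K$ is infinite, it contains
disjoint nonempty clopen sets $K_1,K_2,\dots$. Put $E_h=G_h^*$ and define $X$ by
\eqref{X}. Then $|X|\le(\cc^+)^{\aleph_0}=\cc^+$. The identity of $E_h$ factors
through $\ell_\infty^{N_h}$ by operators of norms at most $\lambda$ and $1$. So
the identity of $X$ factors, with the same bounds, through the $1$-injective
space $(\bigoplus_hC(K_h,\ell_\infty^{N_h}))_\infty$. Thus $X$ is
$\lambda$-injective.

Suppose that $X$ is $C$-isomorphic to a Banach lattice. By Theorem~\ref{fibres},
each $G_h$ has a normalized $C$-unconditional basis $(g_l)$. We recall the
argument of Lindenstrauss and Pe\l czy\'nski \cite{LP68} which identifies such a
basis. By the Minkowski and Khintchine inequalities in $\ell_1^{N_h}$, the map
$\Theta(\sum a_lg_l)=(a_l)$ from $G_h$ to $\ell_2$ has norm at most $\sqrt3\,C$.
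Grothendieck's theorem says that every operator $T:\ell_1^N\to\ell_2$ satisfies
$\sum_l\|Tx_l\|\le2\|T\|\max_\pm\|\sum_l\pm x_l\|$ for all finite families
$(x_l)$. Applying it to $\Theta P$, where $P$ is the projection onto $G_h$, we
obtain
\[
\Big\|\sum_la_lg_l\Big\|\le\sum_l|a_l|\le4\lambda C^2\Big\|\sum_la_lg_l\Big\| .
\]
So $G_h$ is $4\lambda C^2$-isomorphic to $\ell_1^M$ with $M=\dim G_h$.
Proposition~\ref{Gh} now gives $2^{h-7}\le(4\lambda^2C^2)^5$ for every $h$, which
is a contradiction.
\end{proof}

\begin{rem}\label{complex}
The same proof, with $G_h\oplus_1G_h$ in place of $G_h$ and $M=2\dim G_h$, shows
that $X\oplus X$ is not isomorphic to a Banach lattice. The underlying real space
of a complex Banach lattice is isomorphic to a real Banach lattice. Hence the
complexification of $X$ is an injective complex space which is not isomorphic to
any complex Banach lattice.
\end{rem}

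\begin{rem}
By Zippin's theorem \cite{Z81}, if the $E_h$ are $(1+\e)$-injective and $\e$ is
small enough, then the space \eqref{X} is isomorphic to a $1$-injective space. We
do not know whether this is true of all $(1+\e)$-injective spaces. We also do not
know whether a space as in Theorem~\ref{main} can have cardinality $\cc$.
\end{rem}

\end{document}
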